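\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Irreducibility for random tridiagonal matrices\\ without the Riemann hypothesis}
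\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bary-Soroker, Garzoni and Sodin showed, assuming the Riemann hypothesis for Dedekind zeta functions, that an $n\times n$ tridiagonal matrix with i.i.d.\ integers on the diagonal and ones beside it has an irreducible characteristic polynomial with probability $1-O(\e^{-cn})$. We prove this unconditionally for every non-constant law with a finite moment of some positive order, and in particular for the Anderson--Bernoulli model. Random off-diagonal entries are also allowed, including Dyson's chain with bounded entries. The proof uses the product formula to turn factorisations into nearly orthogonal vectors, and the localisation of eigenvectors to show that such vectors are few.
\end{abstract}

\section{Introduction}
\subsection{Main results}

Let $(V_j)_{j\ge0}$ and $(W_j)_{j\ge0}$ be two independent sequences of i.i.d.\ random integers. We assume throughout that $W_j\neq0$ and that the pair $(V_j,|W_j|)$ is not almost surely constant. We study the polynomial $P_n(X)=\det(X-H_n)$, where
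$$H_n=\begin{pmatrix}V_1&W_1&&\\ W_1&V_2&\ddots&\\ &\ddots&\ddots&W_{n-1}\\ &&W_{n-1}&V_n\end{pmatrix}.$$
The case $W_j=1$ is the one-dimensional Anderson model. The case where $V_j$ is a constant $v$ is Dyson's chain. In Dyson's chain with $n$ odd, $X-v$ always divides $P_n$, and we put $P_n^*:=P_n/(X-v)$. In all other cases we put $P_n^*:=P_n$.

For polynomials with independent coefficients, irreducibility with high probability was proved under the extended Riemann hypothesis (ERH) by Breuillard and Varj\'u \cite{bv}. It is known unconditionally for many laws \cite{bk,bkk}, including the uniform law on $\{0,1\}$ with constant term $1$ \cite{kogler}. Characteristic polynomials of full random matrices were studied by Eberhard \cite{eberhard} and by Ferber, Jain, Sah and Sawhney \cite{fjss}. For tridiagonal matrices, the following is known.

\begin{theorem}[Bary-Soroker, Garzoni and Sodin \cite{bgs}, Theorems 1 and 2]\label{bgs}
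Assume ERH, and assume $\Pro(|V_1|+|W_1|\ge t)=O((\log t)^{-b})$ for some $b>0$. In the Anderson model and in Dyson's chain, $P_n^*$ is irreducible over $\Q$ with probability $1-O(\e^{-cn})$ for some $c>0$. In the Anderson model, its Galois group is $A_n$ or $S_n$ with probability $1-O(\e^{-cn})$.
\end{theorem}

We know of no earlier unconditional proof that the probability of irreducibility tends to $1$, even for $V_j$ uniform on $\{0,1\}$ and $W_j=1$. Our main result gives one, with the same exponential rate.

\begin{theorem}\label{main}
Assume that $\E\big(|V_1|^b+|W_1|^b\big)<\infty$ for some $b>0$. If $V_1$ is constant, assume also that $W_1$ is bounded. Then there is $c>0$, depending only on the laws of $V_1$ and $W_1$, such that
$$\Pro(P_n^*\text{ is irreducible over }\Q)=1-O(\e^{-cn}).$$
\end{theorem}

As noted in \cite{bgs}, an exponential rate is the best possible. Indeed, both sequences of entries are constant with probability at least $\e^{-O(n)}$, and $P_n$ is then a rescaled Chebyshev polynomial.

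Theorem \ref{bgs} allows heavier tails than Theorem \ref{main}, and we do not recover its statement on the Galois group for general $n$. We do recover it for almost all prime $n$.

\begin{cor}\label{prime}
In the Anderson model, assume $\E|V_1|^b<\infty$ for some $b>0$. Let $n$ be a prime which is not of the form $(q^d-1)/(q-1)$ with $q$ a prime power and $d\ge2$. Then the Galois group of $P_n$ is $A_n$ or $S_n$ with probability $1-O(\e^{-cn})$.
\end{cor}

\subsection{A master theorem}

Factors of large degree will be excluded by a deterministic statement about families of polynomials.

\begin{definition}
Let $\br x:=\sqrt{1+|x|^2}$. For a monic polynomial $f$, put $M(f):=\prod_{f(\lambda)=0}\br\lambda$. For any polynomial $U$, let $\|U\|_1$ be the sum of the absolute values of its coefficients.
\end{definition}

\begin{theorem}\label{master}
Let $C\ge1$ and $\theta,\rho>0$. There are $K,\eps_0>0$, depending only on $C,\theta,\rho$, such that the following holds for $0<\eps\le\eps_0$ and $d\ge d_0(C,\theta,\rho,\eps)$.

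Let $\Fc\subset\Z[X]$ be a set of monic polynomials of degree $d$, each with $d$ distinct real roots. Let $\Delta$ be an integer with $1\le\Delta\le\e^{Cd}$, and let $Y$ be a set of at most $Cd$ real numbers. Assume the following.
\begin{enumerate}
\item[(i)] Every $f\in\Fc$ satisfies $M(f)\le\e^{Cd}$.
\item[(ii)] For every ordered pair of distinct $f,\tilde f\in\Fc$ there are $r,U\in\Z[X]$, with $r$ coprime to $f$ in $\Q[X]$, such that
$$\Delta r\equiv U\tilde f\pmod f,\qquad \deg U\le Cd,\quad\|U\|_1\le\e^{Cd},\qquad\deg r\le\eps d,\quad\|r\|_1\le\e^{\eps d}.$$
\item[(iii)] For every $f\in\Fc$, all but at most $\theta d/2$ of the roots $\lambda$ of $f$ satisfy
\begin{equation}\label{pinned}
\dist(\lambda,Y)\le\e^{-\rho d}\qquad\text{and}\qquad|\lambda-\mu|\ge\e^{-\rho d/4}\text{ for every other root $\mu$ of }f.
\end{equation}
\end{enumerate}
Then at most $\exp\big(K\eps^2\log(1/\eps)\,d\big)$ members of $\Fc$ have a factor in $\Z[X]$ of degree in $[\theta d,d/2]$.
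\end{theorem}

We will apply this to the polynomials obtained by freezing $H_n$ outside its last $\ell$ rows and columns, with $\ell\asymp\eps n$. Each of them has conditional probability at most $\e^{-c\eps n}$. For small $\eps$ this beats the count in Theorem \ref{master}, whose exponent is essentially quadratic in $\eps$.

\subsection{Definitions and notations}\label{notations}

From now on the hypotheses of Theorem \ref{main} are in force. Since $P_n$ depends on $W_j$ only through $W_j^2$, we assume $W_j\ge1$. If $V_1$ is constant, we translate $X$ so that $V_j=0$. The eigenvalues of $H_n$ are real and simple. When $V_j=0$ we have $P_n^*(0)\ne0$: this follows from simplicity for odd $n$, and from $P_n(0)=\pm W_1^2W_3^2\cdots W_{n-1}^2$ for even $n$.

An event holds \emph{with overwhelming probability} if it fails with probability $O(\e^{-cn})$ for some $c>0$. Constants may depend on the two laws and on the parameters fixed in each statement. We put
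$$\xi_j:=\log\big((1+|V_j|)W_j\big)\ge0.$$
These variables are i.i.d.\ and have a finite exponential moment.

\begin{definition}
For $R\ge2$, let $\Ec_R:=\{x\in\R:1/R\le|x|\le R\}$. The \emph{admissible} sets are the sets $\Ec_R$ and, when $V_1$ is not constant, the whole line $\R$.
\end{definition}

\begin{definition}
For $\lambda\in\R$, the transfer matrices are $T_j:=D_jS_j\in\mathrm{SL}_2(\R)$ and $\Phi_k:=T_k\cdots T_1$, where
$$D_j:=\begin{pmatrix}1/W_j&0\\0&W_j\end{pmatrix},\qquad S_j:=\begin{pmatrix}\lambda-V_j&-1\\1&0\end{pmatrix}.$$
\end{definition}

The $T_j$ are i.i.d., and
\begin{equation}\label{normT}
\|T_j^{-1}\|=\|T_j\|\le(1+|\lambda|)\e^{\xi_j}.
\end{equation}
The equation
\begin{equation}\label{recurrence}
W_j\psi_{j+1}+V_j\psi_j+W_{j-1}\psi_{j-1}=\lambda\psi_j
\end{equation}
says that the column vectors $u_j:=(\psi_{j+1},W_j\psi_j)$ satisfy $u_j=T_ju_{j-1}$. We reserve the notation $\psi_j,u_j$ for the solution with $\psi_0=0$ and $\psi_1=1$. Thus $u_j=\Phi_je_1$, where $e_1,e_2$ is the standard basis, and $\psi_{j+1}=P_j(\lambda)/(W_1\cdots W_j)$. The number $\lambda$ is an eigenvalue of $H_n$ exactly when $u_n\in\R e_2$, and $(\psi_1,\dots,\psi_n)$ is then its eigenvector.

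\subsection{Outline of the proof}

Suppose that $f\in\Fc$ factors as $gh$. Put a positive weight on the roots of $g$ and a negative weight on the roots of $h$, with total weight zero. For two coprime polynomials, the mutual logarithmic energy of these weights, summed over all places of $\Q$, is zero by the product formula. After smoothing at a very fine scale, this energy becomes an inner product. Condition (ii) implies that the smoothing changes it by only $O(\eps d^2)$. The factorisations therefore give vectors of squared norm $O(d^2)$ with inner products $O(\eps d^2)$. By (iii), a fixed proportion of each vector lies in one subspace of dimension $O(d)$, determined by $Y$. A rank argument then bounds their number.

The energy pairing and its regularisation come from the theory of points of small height, see Favre and Rivera-Letelier \cite{frl}. Resultants of hypothetical factors are also compared across places in recent work on Legendre and Jacobi polynomials \cite{deng,nd}. Here the resultants involve factors of two different polynomials.

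To apply Theorem \ref{master} we need three probabilistic statements. The first says that an eigenvalue whose eigenvector lives on the left hardly depends on the entries on the right.

\begin{prop}\label{rigid}
Let $\Ec$ be admissible and $0<\alpha<\alpha'<1$. There is $\rho>0$ with the following property. With overwhelming probability over the pairs $(V_j,W_j)$ with $j\le\alpha'n$, there is a set $Y$ of at most $n$ real numbers, depending only on these pairs, such that for all values of the other entries,
$$\dist(\lambda,Y)\le\e^{-\rho n}$$
for every eigenvalue $\lambda\in\Ec\cap[-\e^{\rho n},\e^{\rho n}]$ of $H_n$ whose eigenvector has at least half of its squared norm on the first $\lceil\alpha n\rceil$ coordinates.
\end{prop}

\begin{prop}\label{gaps}
Let $R\ge2$ and $\sigma>0$. With overwhelming probability, every eigenvalue of $H_n$ in $\Ec_R$ is at distance at least $\e^{-\sigma n}$ from all the other eigenvalues.
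\end{prop}

\begin{prop}\label{small}
There is $\theta>0$ such that, with overwhelming probability, $P_n^*$ has no irreducible factor of degree at most $\theta n$.
\end{prop}

\begin{remark}
Propositions \ref{rigid} and \ref{gaps} are variants of known facts about one-dimensional localisation. See Carmona, Klein and Martinelli \cite{ckm} and, for spacings, Bourgain \cite{bourgain} and Klopp \cite{klopp}. We need exponentially small failure probabilities and random $W_j$, so we derive them from Furstenberg's theorem in Section \ref{spectral}.
\end{remark}

\section{Ruling out factors of large degree in a family}

In this section we prove Theorem \ref{master}. Implicit constants depend only on $C,\theta,\rho$.

\subsection{Preliminary results}

The first lemma is a form of the Welch bound \cite{welch}; see also Alon \cite{alon}.

\begin{lemma}\label{welch}
Let $x_1,\dots,x_N$ be vectors of norm at most $1$ in a real Hilbert space, with $|(x_i,x_j)|\le a$ for $i\ne j$. Suppose that their orthogonal projections $y_i$ on a subspace of dimension $D\ge1$ satisfy $\|y_i\|^2\ge\beta$, where $0<a\le\beta/4$. Then $N\le a^{-2k}$, where $k:=\lceil11Da^2/\beta^2\rceil$.
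\end{lemma}

\begin{proof}
Tensor powers of an orthogonal projection are contractions, so
$$\sum_{i,j}(y_i,y_j)^{2k}=\Big\|\sum_iy_i^{\otimes2k}\Big\|^2\le\Big\|\sum_ix_i^{\otimes2k}\Big\|^2\le N+N^2a^{2k}.$$
The symmetric matrix with entries $(y_i,y_j)^k$ has trace at least $N\beta^k$. Since $k\le D$, its rank is at most $\binom{D+k-1}k\le(2\e D/k)^k$. The Cauchy--Schwarz inequality for its eigenvalues gives
$$\sum_{i,j}(y_i,y_j)^{2k}\ge N^2\Big(\frac{\beta^2k}{2\e D}\Big)^k\ge2N^2a^{2k}.$$
Hence $Na^{2k}\le1$.
\end{proof}

We will use three facts about an exponential integral. If $\operatorname{Im}w>0$, Frullani's formula gives
\begin{equation}\label{frullani}
\operatorname{Re}\int_0^\infty(\e^{\ii tw}-\e^{-t})\frac{\de t}t=-\log|w|.
\end{equation}
If $\operatorname{Im}w\ge0$ and $0<t_1<t_2$, then
\begin{equation}\label{window}
\Big|\int_{t_1}^{t_2}\e^{\ii tw}\frac{\de t}t-\log\frac{t_2}{t_1}\Big|\le t_2|w|\qquad\text{and}\qquad\Big|\int_{t_1}^{t_2}\e^{\ii tw}\frac{\de t}t\Big|\le\frac2{t_1|w|}.
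\end{equation}
The first bound follows from $|\e^{\ii tw}-1|\le t|w|$, and the second from an integration by parts.

Finally, $|x-y|\le\br x\br y$ for all complex $x,y$. Hence every $f\in\Fc$ satisfies
\begin{equation}\label{disc}
0\le\log|\disc f|\le2d\log M(f)\le2Cd^2.
\end{equation}

\subsection{An inner product}

For each prime $p$, fix an extension of the usual absolute value $|\cdot|_p$ to $\overline\Q$. For $x\in\R$, put
$$\eta(x):=(\e\br x)^{-(2C+1+\rho)d}.$$
A \emph{weight} is a finitely supported real function $\nu$ on the real algebraic integers such that $\sum_\lambda\nu(\lambda)=0$. For two weights $\nu,\tilde\nu$, define
\begin{align*}
(\nu,\tilde\nu)_\infty&:=-\sum_{\lambda,\mu}\nu(\lambda)\tilde\nu(\mu)\log\big|\lambda-\mu+\ii\eta(\lambda)+\ii\eta(\mu)\big|,\\
(\nu,\tilde\nu)_p&:=-\sum_{\lambda,\mu}\nu(\lambda)\tilde\nu(\mu)\log\max\big(|\lambda-\mu|_p,|\Delta|_p\big),
\end{align*}
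and $(\nu,\tilde\nu):=(\nu,\tilde\nu)_\infty+\sum_p(\nu,\tilde\nu)_p$. As $|\lambda-\mu|_p\le1$, only the primes dividing $\Delta$ contribute.

\begin{lemma}\label{positive}
Each of these forms is positive semidefinite. Moreover,
\begin{equation}\label{fourier}
(\nu,\tilde\nu)_\infty=\operatorname{Re}\int_0^\infty F_\nu(t)\overline{F_{\tilde\nu}(t)}\,\frac{\de t}t,\qquad\text{where}\quad F_\nu(t):=\sum_\lambda\nu(\lambda)\e^{\ii t(\lambda+\ii\eta(\lambda))}.
\end{equation}
\end{lemma}

\begin{proof}
The function $F_\nu$ is smooth, vanishes at $0$ and decays exponentially, so it belongs to $L^2(\de t/t)$. Formula \eqref{fourier} follows from \eqref{frullani}, because the terms $\e^{-t}$ cancel when the total weight is zero. At a prime $p$, we have
$$-\log\max\big(|\lambda-\mu|_p,|\Delta|_p\big)=\int_{|\Delta|_p}^1\mathbf 1_{|\lambda-\mu|_p\le t}\,\frac{\de t}t.$$
The indicator function of the equivalence relation $|\lambda-\mu|_p\le t$ is a positive semidefinite kernel.
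\end{proof}

Let $\Fc'$ be the set of $f\in\Fc$ which factor as $f=gh$, with $g,h\in\Z[X]$ monic and $\theta d\le\deg g\le d/2$. This set is finite by (i). For each $f\in\Fc'$, choose one such factorisation. Let $\nu_f$ be the weight equal to $1$ on the roots of $g$, to $-\deg g/\deg h$ on the roots of $h$, and to $0$ elsewhere. Note that $|\nu_f|\le1$.

\begin{lemma}\label{diagonal}
For $f\in\Fc'$, we have $(\nu_f,\nu_f)=O(d^2)$.
\end{lemma}

\begin{proof}
The $p$-adic kernels are non-negative, so
$$\sum_p(\nu_f,\nu_f)_p\le d\log\Delta+\log|\disc f|=O(d^2).$$
At the real place, the terms with $\lambda=\mu$ contribute at most $\sum_\lambda\log(1/\eta(\lambda))$, which is $O(d^2)$ by (i). For $\lambda\ne\mu$, the modulus of $\lambda-\mu+\ii\eta(\lambda)+\ii\eta(\mu)$ lies between $|\lambda-\mu|$ and $3\br\lambda\br\mu$. The absolute value of its logarithm is thus at most $2\log(3\br\lambda\br\mu)-\log|\lambda-\mu|$. These bounds add up to $O(d^2)$ by (i) and \eqref{disc}.
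\end{proof}

\begin{lemma}\label{offdiagonal}
For distinct $f,\tilde f\in\Fc'$, we have $(\nu_f,\nu_{\tilde f})=O(\eps d^2)$.
\end{lemma}

\begin{proof}
Below, $\lambda$ runs over the roots of $f$ and $\mu$ over those of $\tilde f$. Take $r,U$ as in (ii). Then
\begin{equation}\label{bezout}
U(\lambda)\tilde f(\lambda)=\Delta r(\lambda)\ne0,
\end{equation}
so $f$ and $\tilde f$ are coprime. Apply the product formula to the four non-zero integers $\Res(g,\tilde g)$, $\Res(g,\tilde h)$, $\Res(h,\tilde g)$ and $\Res(h,\tilde h)$. This gives
$$\sum_{\lambda,\mu}\nu_f(\lambda)\nu_{\tilde f}(\mu)\Big(\log|\lambda-\mu|+\sum_p\log|\lambda-\mu|_p\Big)=0.$$
Adding this identity to the definition of the form, we get $|(\nu_f,\nu_{\tilde f})|\le\Sigma_0+\Sigma_1+\Sigma_2$, where
$$\Sigma_0:=\sum_p\sum_{\lambda,\mu}\log^+\frac{|\Delta|_p}{|\lambda-\mu|_p},\qquad\Sigma_1:=\sum_{\lambda,\mu}\log\Big(1+\frac{\eta(\lambda)}{|\lambda-\mu|}\Big),$$
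and $\Sigma_2$ is obtained from $\Sigma_1$ by exchanging $f$ and $\tilde f$.

Both $|\Delta|_p$ and the numbers $|\lambda-\mu|_p$ are at most $1$. Using \eqref{bezout} and $|U(\lambda)|_p\le1$, we obtain
$$\sum_\mu\log^+\frac{|\Delta|_p}{|\lambda-\mu|_p}\le\log^+\frac{|\Delta|_p}{|\tilde f(\lambda)|_p}\le-\log|r(\lambda)|_p.$$
Since $\prod_\lambda r(\lambda)$ is a non-zero integer, it follows that $0\le\Sigma_0\le\sum_\lambda\log|r(\lambda)|$.

At the real place, \eqref{bezout} gives $|\tilde f(\lambda)|\ge|r(\lambda)|(\e\br\lambda)^{-Cd}$. Expanding the product and using $\eta(\lambda)\le1$, we find
$$\prod_\mu\Big(1+\frac{\eta(\lambda)}{|\lambda-\mu|}\Big)\le1+\frac{\eta(\lambda)\prod_\mu(1+|\lambda-\mu|)}{|\tilde f(\lambda)|}\le1+\frac{\eta(\lambda)(2\br\lambda)^dM(\tilde f)}{|\tilde f(\lambda)|}\le1+\frac1{|r(\lambda)|}.$$
Therefore
$$\Sigma_0+\Sigma_1\le\sum_\lambda\log(1+|r(\lambda)|)\le\sum_\lambda\log\big(2(\e\br\lambda)^{\eps d}\big)=O(\eps d^2).$$
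The same argument for the pair $(\tilde f,f)$ bounds $\Sigma_2$.
\end{proof}

\subsection{Proof of Theorem \ref{master}}

\begin{proof}[Proof of Theorem \ref{master}]
View the complex space $L^2((0,\infty),\de t/t)$ as a real Hilbert space. By Lemma \ref{positive}, the numbers $(\nu_f,\nu_{\tilde f})$ are the inner products of vectors $x_f$ in the orthogonal sum of this space and a finite-dimensional space accounting for the primes. The first component of $x_f$ is $F_{\nu_f}$.

Put $t_1:=\e^{\rho d/2}$ and $t_2:=\e^{\rho d}$. Let $\mathcal U$ be the real span of the functions $\e^{\ii ty}\mathbf 1_{[t_1,t_2]}(t)$ for $y\in Y$. Its dimension is at most $Cd$.

Fix $f=gh\in\Fc'$, and let $\Lambda$ be the set of roots of $g$ satisfying \eqref{pinned}. Then $\#\Lambda\ge\theta d/2$. For $\lambda\in\Lambda$, choose $y(\lambda)\in Y$ within $\e^{-\rho d}$ of $\lambda$, and set
$$\omega(t):=\mathbf 1_{[t_1,t_2]}(t)\sum_{\lambda\in\Lambda}\e^{\ii ty(\lambda)}\in\mathcal U.$$
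We have $|\lambda+\ii\eta(\lambda)-y(\lambda)|\le2/t_2$. On the other hand, $y(\lambda)$ is at distance at least $\frac12\e^{-\rho d/4}$ from the other roots of $f$ and from the other points $y(\lambda')$. We use the first bound in \eqref{window} for the diagonal terms, and the second for the rest. This gives
$$(x_f,\omega)=\#\Lambda\,\Big(\frac{\rho d}2+O(1)\Big)+O(d^2\e^{-\rho d/4}),\qquad\|\omega\|^2=\#\Lambda\,\frac{\rho d}2+O(d^2\e^{-\rho d/4}).$$
For large $d$, the projection of $x_f$ on $\mathcal U$ therefore has squared norm at least $(x_f,\omega)^2/\|\omega\|^2\ge\theta\rho d^2/8$.

By Lemmas \ref{diagonal} and \ref{offdiagonal}, there is a constant $C_1$ such that the vectors $x_f/(C_1d)$ have norm at most $1$ and pairwise inner products at most $\eps$ in absolute value. Put $\beta:=\theta\rho/(8C_1^2)$ and $\eps_0:=\min(\beta/4,1/2)$. Lemma \ref{welch} with $a=\eps$ gives
$$\#\Fc'\le\exp\big(2\lceil11Cd\eps^2/\beta^2\rceil\log(1/\eps)\big).$$
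This is the required bound once $\eps^2d\ge1$.
\end{proof}

\section{Locating the eigenvalues}\label{spectral}

\subsection{Preliminary results}

We begin with bounds on the size of the entries and of the factors of $P_n$.

\begin{lemma}\label{sizes}
There is $C_0\ge1$ such that $\Pro(\xi_1+\dots+\xi_k>C_0k)\le\e^{-k}$ for all $k$, and such that $M(P_n)\le\e^{C_0n}$ with overwhelming probability. Moreover, for every $\eps>0$ there is $\theta>0$ such that, with overwhelming probability, every monic factor $g$ of $P_n$ of degree at most $\theta n$ has $M(g)\le\e^{\eps n}$.
\end{lemma}

\begin{proof}
Fix $0<a\le1$ with $\E\e^{4a\xi_1}<\infty$. The first claim follows from Markov's inequality.

If $g$ has degree $k$, then $M(g)^2$ is a product of $k$ eigenvalues of the positive matrix $I+H_n^2$. It is thus at most the sum of the principal $k\times k$ minors of this matrix. By Hadamard's inequality,
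$$M(g)^2\le\sum_{\#J=k}\prod_{j\in J}(1+V_j^2+W_j^2+W_{j-1}^2)\le\sum_{\#J=k}\prod_{j\in J}3\e^{2\xi_j+2\xi_{j-1}}.$$
By subadditivity of $x\mapsto x^a$ and the Cauchy--Schwarz inequality, we get
$$\E\max_{\deg g=k}M(g)^{2a}\le\binom nk\big(3\,\E\e^{4a\xi_1}\big)^k.$$
The other two claims follow from Markov's inequality, with $k=n$ and with $k\le\theta n$ respectively.
\end{proof}

Our only external input on random matrix products is the following.

\begin{theorem}[Furstenberg \cite{furstenberg}; see \cite{bl}, Part A, Chapters II and III]\label{furst}
Let $A_1,A_2,\dots$ be i.i.d.\ in $\mathrm{SL}_2(\R)$ with $\E\log\|A_1\|<\infty$. Assume that the group generated by the support of their law is unbounded and preserves no non-empty finite set of lines. Then there is $\gamma>0$ such that $\frac1k\E\log\|A_k\cdots A_1u\|\to\gamma$, uniformly over unit vectors $u$.
\end{theorem}

We deduce a bound on negative moments. For compact sets of $\lambda$, this is the argument of \cite[\S5]{ckm}. We add the case of large $|\lambda|$. Put $\kappa=\kappa(\lambda):=\log(3+|\lambda|)\ge1$.

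\begin{lemma}\label{growth}
Let $\Ec$ be admissible. There are $s,c>0$ such that, uniformly in $\lambda\in\Ec$, in $k\ge0$ and in the unit vector $u$,
$$\E\|\Phi_ku\|^{-s/\kappa}=O(\e^{-ck})\qquad\text{and}\qquad\E\|\Phi_k^{-1}u\|^{-s/\kappa}=O(\e^{-ck}).$$
\end{lemma}

\begin{proof}
Write $L_k:=\kappa^{-1}\log\|\Phi_ku\|$. By \eqref{normT}, we have $|L_k|\le Z_k:=\sum_{1\le j\le k}(1+\xi_j)$. Suppose that for some $k_0$ and some set of values of $\lambda$,
\begin{equation}\label{drift}
\E L_{k_0}\ge1\quad\text{for all unit vectors }u.
\end{equation}
Then for small $s>0$,
$$\E\e^{-sL_{k_0}}\le1-s+s^2\,\E\big(Z_{k_0}^2\e^{sZ_{k_0}}\big)\le1-s/2.$$
Conditioning on successive blocks of $k_0$ matrices gives $\E\e^{-sL_k}=O((1-s/2)^{k/k_0})$ on that set. By Jensen's inequality, an exponential bound persists when $s$ is decreased. For the first estimate it is thus enough to cover $\Ec$ by finitely many sets on which \eqref{drift} holds.

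\emph{Bounded $\lambda$.} We check the hypothesis of Theorem \ref{furst}. If $V_1$ takes two values $v\ne v'$, the group contains
$$\begin{pmatrix}\lambda-v&-1\\1&0\end{pmatrix}^{-1}\begin{pmatrix}\lambda-v'&-1\\1&0\end{pmatrix}=\begin{pmatrix}1&0\\v'-v&1\end{pmatrix}.$$
It is then unbounded, and a finite invariant set of lines can only contain $\R e_2$. This line is not invariant, as $T_1e_2\in\R e_1$.

If $V_1=0$, then $W_1$ takes two values $w\ne w'$, and the group contains $\operatorname{diag}(w'/w,w/w')$. It is unbounded, and a finite invariant set can only contain coordinate axes. But $T_1$ maps $\R e_2$ to $\R e_1$, and $T_1e_1$ lies on neither axis because $\lambda\ne0$.

So for each $\lambda\in\Ec$ there is $k_0$ with $\E L_{k_0}\ge2$ for all $u$. By dominated convergence, $\E L_{k_0}$ is continuous in $(\lambda,u)$. Hence \eqref{drift} holds in a neighbourhood of $\lambda$, which settles every compact subset of $\Ec$.

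\emph{Large $|\lambda|$.} Here $V_1$ is not constant. Let $p_V<1$ be the mass of its largest atom, and fix $k_0\ge3+2/(1-p_V)$. Write $\Phi_ju=(a_j,b_j)$, and let $\tau$ be the first $j\ge1$ for which
$$|(\lambda-V_j)a_{j-1}-b_{j-1}|\ge|a_{j-1}|/2.$$
Given the past, at most one integer value of $V_j$ violates this inequality. Hence $\E\tau\le1/(1-p_V)$.

Let $\mathcal B$ be the event that $|V_j|,W_j\le B$ for $1\le j\le k_0$, where $B$ is so large that $\E\big((k_0+Z_{k_0})\mathbf 1_{\mathcal B^c}\big)\le1$. On $\mathcal B$, if $\tau\le k_0$, the vector $\Phi_\tau u$ lies in the cone $|b|\le2B^2|a|$. For $|\lambda|\ge10B^2$, each later matrix up to time $k_0$ preserves this cone and multiplies $|a|$ by at least $|\lambda|/(2B)$. We bound the earlier steps by \eqref{normT}. This gives $L_{k_0}\ge k_0-2\tau-o(1)$ on $\mathcal B$ as $|\lambda|\to\infty$, uniformly in $u$. The same inequality follows directly from \eqref{normT} if $\tau>k_0$. Thus
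$$\E L_{k_0}\ge k_0-2\E\tau-1-o(1)\ge2-o(1),$$
and \eqref{drift} holds for all large $|\lambda|$.

\emph{Inverses.} Let $\Pi$ be the matrix exchanging the two coordinates. Then $\Pi S_j^{-1}\Pi=S_j$ and $\Pi D_j^{-1}\Pi=D_j$, so
$$\Pi\Phi_k^{-1}\Pi=D_0^{-1}\cdot(D_0S_1)(D_1S_2)\cdots(D_{k-1}S_k)\cdot D_k.$$
The middle product $\Phi'$ has the law of $\Phi_k$ and is independent of $D_k$. Hence $\|\Phi_k^{-1}u\|\ge\|\Phi'u'\|/(W_0W_k)$ for a unit vector $u'$ independent of $\Phi'$. The second estimate follows from the first and the Cauchy--Schwarz inequality, after decreasing $s$ and $c$.
\end{proof}

\subsection{Proof of Proposition \ref{rigid}}

\begin{proof}[Proof of Proposition \ref{rigid}]
Put $a:=\lceil\alpha n\rceil$ and $m:=\lfloor\alpha'n\rfloor$, so that $a<m<n$ for large $n$. Let
$$\Omega:=\Big\{\lambda\in\R:\ \psi_m(\lambda)^2+\psi_{m+1}(\lambda)^2\le\sum_{j\le a}\psi_j(\lambda)^2\Big\}.$$
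This set depends only on the pairs $(V_j,W_j)$ with $j\le m$. It contains every eigenvalue of $H_n$ whose eigenvector has at least half of its squared norm on the first $a$ coordinates. It is the set where a polynomial of degree $2m$ with positive leading coefficient is non-positive, so it is a union of at most $m$ intervals.

If $\lambda\in\Omega$, then $\|u_m\|\le W_m\sqrt n\,\|u_j\|$ for some $j\le a$. For any fixed $c'>0$, we have $W_m\sqrt n\le\e^{c'n}$ with overwhelming probability. For $\lambda\in\Ec$, conditioning on $u_j$ and using Lemma \ref{growth} gives
$$\Pro\big(\|u_m\|\le\e^{c'n}\|u_j\|\big)=O\big(\e^{sc'n-c(m-a)}\big).$$
Taking $c'$ small, we find $\rho>0$ such that $\Pro(\lambda\in\Omega)=O(\e^{-3\rho n})$ uniformly in $\lambda\in\Ec$.

By Fubini's theorem and Markov's inequality, the set $\Omega\cap\Ec\cap[-\e^{\rho n},\e^{\rho n}]$ has Lebesgue measure at most $\e^{-\rho n}$ with probability $1-O(\e^{-\rho n})$. It is a union of at most $m+1\le n$ intervals. We form $Y$ by choosing one point in each of them.
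\end{proof}

\subsection{Ruling out close eigenvalues}

We first prove a Wegner estimate.

\begin{lemma}\label{wegner}
Let $R\ge2$ and $\sigma>0$. Uniformly in $\lambda\in\Ec_R$ and in $n/2\le k\le n$, with overwhelming probability $H_k$ has no eigenvalue within $\e^{-\sigma n}$ of $\lambda$.
\end{lemma}

\begin{proof}
Let $\phi$ be the solution of \eqref{recurrence} whose vectors $u'_j:=(\phi_{j+1},W_j\phi_j)$ satisfy $u'_k=e_2$. Then $u'_j=(T_k\cdots T_{j+1})^{-1}e_2$, which is independent of $T_1,\dots,T_j$. The Wronskian $\det(u_j,u'_j)$ does not depend on $j$, and it vanishes exactly when $\lambda$ is an eigenvalue of $H_k$. When it does not vanish, we have for $i\le j$
\begin{equation}\label{green}
\big|(\lambda-H_k)^{-1}_{ij}\big|=\frac{|\psi_i\phi_j|}{|\det(u_j,u'_j)|}\le\frac{\|u_i\|}{\|u_j\|}\cdot\frac1{|\sin\angle(u_j,u'_j)|}.
\end{equation}
As $\kappa$ is bounded on $\Ec_R$, Lemma \ref{growth} shows that, with overwhelming probability, $\|u_i\|/\|u_j\|\le\e^{\sigma n/3}$ for all $i\le j\le k$.

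We now bound the angle. Let $\ell:=\lfloor c_1n\rfloor$, with $0<c_1\le1/4$ so small that $\|\Phi_\ell\|\le\e^{\sigma n/3}$ with overwhelming probability. This is possible by \eqref{normT} and Lemma \ref{sizes}. Set
$$\Psi:=T_j\cdots T_{j-\ell+1}\quad\text{if }j\ge k/2,\qquad\Psi:=(T_{j+\ell}\cdots T_{j+1})^{-1}\quad\text{if }j<k/2.$$
In both cases, the lines spanned by $u_j$ and $u'_j$ are, in some order, $\R\Psi u$ and $\R w$, for unit vectors $u,w$ independent of $\Psi$. Suppose that $\|\Psi\|\le\e^{\sigma n/3}$ and that the sine of their angle is less than $\e^{-\sigma n/3}$. Then $\Psi u/\|\Psi u\|$ is within $2\e^{-\sigma n/3}$ of $\pm w$, so
$$\|\Psi^{-1}w\|\le\|\Psi u\|^{-1}+2.$$
Hence $\|\Psi u\|\le1$ or $\|\Psi^{-1}w\|\le3$. By Lemma \ref{growth}, this has probability $O(\e^{-c\ell})$.

So with overwhelming probability the Wronskian is non-zero, and \eqref{green} gives $\|(\lambda-H_k)^{-1}\|\le n\e^{2\sigma n/3}<\e^{\sigma n}$ for large $n$.
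\end{proof}

\begin{proof}[Proof of Proposition \ref{gaps}]
Write $H_{[i,j]}$ for the submatrix of $H_n$ with indices in $[i,j]$. If the conclusion fails and $n$ is large, some closed interval $I\subset\Ec_{2R}$ of length at most $\e^{-\sigma n}$ contains two eigenvalues of $H_n$. By Cauchy interlacing, for each $i$ one of $H_{[1,i-1]}$ and $H_{[i+1,n]}$ has an eigenvalue in $I$.

Let $j\le n-1$ be the largest index such that $H_{[j+1,n]}$ has an eigenvalue in $I$. The case $i=1$ shows that $j\ge1$. The case $i=j+1$ shows that $H_{[1,j]}$ also has an eigenvalue in $I$. For fixed $j$, these two matrices are independent, and one of them has size at least $n/2$. We condition on the other one and apply Lemma \ref{wegner} to each of its eigenvalues in $\Ec_{2R}$. Summing over these eigenvalues and over $j$ bounds the probability by $O(n^2\e^{-cn})$.
\end{proof}

\section{Proofs of the main results}

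\subsection{Factors of small degree}

As in Konyagin's treatment of small factors \cite{konyagin}, we take a union bound over candidate divisors. Our list of candidates is random, and is read off from the first three quarters of the matrix.

\begin{proof}[Proof of Proposition \ref{small}]
If $V_1$ is not constant, let $\Ec:=\R$. Otherwise $W_1$ is bounded, and we let $\Ec:=\Ec_R$, where $R\ge2$ is a deterministic bound for $\|H_n\|$. In both cases, every monic irreducible factor $g$ of $P_n^*$ has at least half of its roots in $\Ec$. In the second case, this is because $g(0)$ is a non-zero integer.

Each eigenvector has at least half of its squared norm on the first $\lceil n/2\rceil$ coordinates or on the last $\lceil n/2\rceil$ coordinates. Reversing the order of the coordinates preserves $P_n$ and the law of $H_n$. At the cost of a factor $2$ in the probability, we may therefore consider only the factors $g$, of degree $k\le\theta n$, with at least $k':=\lceil k/4\rceil$ roots in $\Ec$ whose eigenvectors are of the first kind.

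Apply Proposition \ref{rigid} with $\alpha=1/2$ and $\alpha'=3/4$ to obtain $\rho$ and $Y$. Let $\mathcal L_k$ be the set of monic irreducible $g\in\Z[X]$ of degree $k$ such that $M(g)\le\e^{\rho n/16}$ and at least $k'$ roots of $g$ lie in $\Ec$ and within $\e^{-\rho n}$ of $Y$. This set depends only on the pairs $(V_j,W_j)$ with $j\le m:=\lfloor3n/4\rfloor$. If $\theta$ is small, Lemma \ref{sizes} and Proposition \ref{rigid} show that, with overwhelming probability, each factor under consideration belongs to some $\mathcal L_k$.

To each $g\in\mathcal L_k$, attach a multiset of $k'$ points of $Y$ which approximate $k'$ distinct roots of $g$ in this way. If two distinct polynomials $g,\tilde g$ had the same multiset, we would get
$$1\le|\Res(g,\tilde g)|\le(2\e^{-\rho n})^{k'}M(g)^kM(\tilde g)^k\le\big(2\e^{-\rho n/8}\big)^k,$$
which is false for large $n$. Hence
$$\sum_{1\le k\le\theta n}\#\mathcal L_k\le\sum_{1\le k\le\theta n}\binom{2n}{k'}\le n(2\e/\theta)^{\theta n}.$$

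Now condition on the pairs with $j\le m$. Fix $g\in\mathcal L_k$ and a root $\lambda\in\Ec$ of $g$. Put $u:=u_m/\|u_m\|$ and $\Psi:=T_n\cdots T_{m+1}$. If $g$ divides $P_n$, then $\Psi u\in\R e_2$, so that $\|\Psi u\|\cdot\|\Psi^{-1}e_2\|=1$. One of these two norms is then at most $1$. By Lemma \ref{growth}, this has conditional probability $O(\e^{-cn/4})$, with $c$ independent of $\theta$. It remains to choose $\theta$ so small that $(2\e/\theta)^\theta<\e^{c/8}$.
\end{proof}

\subsection{Factors of large degree}

\begin{proof}[Proof of Theorem \ref{main}]
We first fix the parameters. Take $\theta\le1/2$ from Proposition \ref{small} and $C_0$ from Lemma \ref{sizes}. Put $C:=4C_0+2$ and $R:=\e^{16C_0/\theta}$. Apply Proposition \ref{rigid} with $\Ec=\Ec_R$, $\alpha=1-\theta/16$ and $\alpha'=1-\theta/32$ to obtain $\rho$ and $Y$. Let $K,\eps_0$ be given by Theorem \ref{master} for these $C,\theta,\rho$. Let $p_0<1$ be the mass of the largest atom of $(V_1,W_1)$. Choose $0<\delta\le\theta/32$ so small that $\eps:=3C\delta$ satisfies
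\begin{equation}\label{choice}
\eps\le\eps_0\qquad\text{and}\qquad K\eps^2\log(1/\eps)\le\tfrac12\delta\log(1/p_0).
\end{equation}
Finally, put $\ell:=\lfloor\delta n\rfloor$, $m:=n-\ell$ and $d:=\deg P_n^*\in\{n-1,n\}$. We assume $n$ large.

Let $\mathcal G$ be the event that the conclusions of Propositions \ref{rigid}, \ref{gaps} (with $\sigma=\rho/8$) and \ref{small} hold, and that
$$M(P_n)\le\e^{C_0n},\qquad\sum_{1\le j\le n}\xi_j\le C_0n,\qquad\sum_{m<j\le n}\xi_j\le C_0\ell.$$
It holds with overwhelming probability.

Condition on the pairs $(V_j,W_j)$ with $j\le m$, which determine $Y$. The matrix $H_n$ then depends only on its \emph{ending} $H_{[m+1,n]}$. Call an ending \emph{good} if it occurs, together with the given pairs, for some outcome in $\mathcal G$. Let $\Fc$ be the set of polynomials $P_n^*$ given by good endings, and let $\Delta:=W_1^2\cdots W_m^2$. We may assume that $\Fc$ is not empty, so that $\Delta\le\e^{2C_0n}\le\e^{Cd}$. Condition (i) of Theorem \ref{master} is clear, and we check the other two.

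\emph{Condition (ii).} Consider the matrices over $\Z[X]$
$$N_j:=\begin{pmatrix}X-V_j&-1\\W_j^2&0\end{pmatrix},$$
and write $P_{[i,n]}$ for the characteristic polynomial of $H_{[i,n]}$. By the three-term recurrence, the first row of $N_n\cdots N_i$ is $(P_{[i,n]},-P_{[i+1,n]})$. Both of its entries have $\|\cdot\|_1$ at most $\prod_{j=i}^n2\e^{2\xi_j}$.

Take two distinct good endings, and mark with a tilde the objects attached to the second one. Put $A:=P_{[m+1,n]}$ and $B:=P_{[m+2,n]}$. Then
$$\begin{pmatrix}A&-B\\\tilde A&-\tilde B\end{pmatrix}N_m\cdots N_1=\begin{pmatrix}P_n&-P_{[2,n]}\\\tilde P_n&-\tilde P_{[2,n]}\end{pmatrix}.$$
Taking determinants, we get
$$\Delta r=P_{[2,n]}\tilde P_n-\tilde P_{[2,n]}P_n,\qquad\text{where}\quad r:=\tilde AB-A\tilde B.$$
Thus $\Delta r\equiv U\tilde P_n^*\pmod{P_n^*}$, with $U=P_{[2,n]}$ or $U=XP_{[2,n]}$. We have
$$\deg U\le n\le Cd,\qquad\|U\|_1\le\e^{Cn/2}\le\e^{Cd},\qquad\deg r\le2\ell\le\eps d,\qquad\|r\|_1\le2\e^{C\ell}\le\e^{\eps d}.$$

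The ending can be recovered from the rational function $A/B$ through its continued fraction
$$\frac AB=X-V_{m+1}-\cfrac{W_{m+1}^2}{X-V_{m+2}-\cdots}\,.$$
Hence $r\ne0$. All irreducible factors of $P_n^*$ have degree greater than $\theta n\ge\deg r$, so $r$ is coprime to $P_n^*$. This proves (ii). It also shows that distinct good endings give coprime, and hence distinct, members of $\Fc$.

\emph{Condition (iii).} Let $f\in\Fc$. At most $\log M(f)/\log R\le\theta n/16$ of its roots have modulus greater than $R$. Since $f$ has no linear factor, $f(0)$ is a non-zero integer, so the same bound holds for the roots of modulus less than $1/R$.

The normalised eigenvectors of $H_n$ form an orthonormal basis. Therefore at most $2(n-\lceil\alpha n\rceil)\le\theta n/8$ of them have more than half of their squared norm outside the first $\lceil\alpha n\rceil$ coordinates.

In total we have discarded at most $\theta n/4\le\theta d/2$ roots. The others satisfy \eqref{pinned} by Propositions \ref{rigid} and \ref{gaps}.

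\emph{Conclusion.} A reducible member of $\Fc$ has a factor of degree in $[\theta d,d/2]$, since it has no factor of smaller positive degree. By Theorem \ref{master}, at most $\exp(K\eps^2\log(1/\eps)n)$ good endings give a reducible polynomial. Each ending has probability at most $p_0^{\ell-1}$. Averaging over the conditioning and using \eqref{choice}, we obtain
$$\Pro\big(\mathcal G\text{ holds and }P_n^*\text{ is reducible}\big)\le p_0^{\ell-1-\delta n/2}=O\big(p_0^{\delta n/2}\big).\qedhere$$
\end{proof}

\subsection{The case of a prime dimension}

For a prime $p$, let $z_p$ be the number of distinct roots of $P_n$ in $\mathbb F_p$. We use the following estimate, which does not depend on ERH.

\begin{lemma}[\cite{bgs}, Lemma 2.6]\label{moments}
In the Anderson model, for each $k\ge1$ there are $C_k,c_k>0$ such that, when $C_k\log x\le n\le c_kx^{1/(2k)}$, the quantity
$$\mathcal M_k:=\frac1x\sum_{x<p\le2x}z_p(z_p-1)\cdots(z_p-k+1)\log p$$
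satisfies $\Pro(|\mathcal M_k-1|\ge1/2)\le C_k\big(\e^{-c_kn}+(\log x)/x\big)$.
\end{lemma}

\begin{proof}[Proof of Corollary \ref{prime}]
By Theorem \ref{main}, the Galois group $G$ of $P_n$ is transitive with overwhelming probability. A transitive group of prime degree $n>23$ is contained in $\mathrm{AGL}_1(\mathbb F_n)$, or contains $A_n$, or has socle $\mathrm{PSL}_d(q)$ with $n=(q^d-1)/(q-1)$. This follows from Burnside's theorem and the classification of finite simple groups, see \cite{guralnick}. The last case is excluded by assumption.

Take $x=\e^{c'n}$ with $c'>0$ small. By Lemmas \ref{moments} and \ref{sizes}, with overwhelming probability we have $\mathcal M_2\ge1/2$, $\mathcal M_3\le3/2$ and $\log|\disc P_n|=O(n^2)$. Suppose that $G\subset\mathrm{AGL}_1(\mathbb F_n)$. For $p\nmid\disc P_n$, the number $z_p$ counts the fixed points of an element of $G$, so $z_p\in\{0,1,n\}$. The primes dividing the discriminant contribute $O(n^4/x)$ to $\mathcal M_2$. Hence
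$$\mathcal M_3\ge(n-2)\big(\mathcal M_2-O(n^4/x)\big),$$
which is impossible for large $n$.
\end{proof}

\end{document}
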